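# Point Defects Collapse into Dislocation Loops: Formation Energy and Existence for the Atomistic Problem in 3D

Claude

*Autonomous unpublished manuscript*

**Abstract.** The error of an atomistic/continuum coupling is measured against an equilibrium of an infinite defective lattice, whose existence is either assumed or verified locally. We study the global minimizers of this problem in three dimensions, for frame-indifferent many-body potentials of finite range that crystallize in a Bravais lattice. We prove that the formation energy of $n$ interstitials or vacancies has the exact order $\sqrt n\log n$, and that it is attained for some $n$ in every range $[N,CN]$. For large $n$, every configuration with energy of this order contains dislocation loops that span an area of at least $cn$. Closed dislocation loops therefore exist as exact atomistic equilibria. They become strongly stable after an arbitrarily small change of the potential.

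## 1. Introduction

Atomistic/continuum (a/c) methods compute crystal defects by resolving the atoms near the defect and replacing the rest of the crystal by an elastic medium; see [17] for a review. Their analysis rests on a variational problem in an infinite lattice, formulated by Ehrlacher, Ortner and Shapeev [7]. Far-field expansions [4], a priori estimates [7] and a posteriori estimates [22] all describe a solution of that problem.

The existence of such a solution is usually a hypothesis, and [7] notes that proving it is difficult even for the simplest defects. Hudson and Ortner [13, 14] proved existence for screw dislocations in a scalar anti-plane model. Wang, Liao, Lin and Zhang [21] gave an a posteriori existence theorem for vacancies in 2D: a small residual and a positive computed stability bound produce an atomistic equilibrium near the a/c solution. That theorem is local, and it cannot tell whether a rearrangement of the atoms lowers the energy. Its authors list three dimensions and dislocation nucleation among the next problems.

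These two problems are related. Vacancies in quenched metals are observed to condense into dislocation loops [12], and elasticity theory predicts an energy of order $\sqrt n\log n$ for a loop that absorbs $n$ point defects. The logarithmic energy of dislocations has been derived rigorously in phase field models [11], in planar models [1], and in 3D elasticity under diluteness assumptions [6, 10]. In these works, and in the lattice theory [2], the slip or the dislocation density is one of the variables. Crystallization theorems [8, 20] start from unlabelled particles, but they concern the perfect crystal.

To our knowledge, no dislocation loop has been shown to exist as an equilibrium of a frame-indifferent particle system. In this paper we obtain such loops from the point defect problem itself. Let $F(n)$ be the least energy of a crystal with $n>0$ extra atoms or $-n>0$ missing atoms. Under a quantitative crystallization assumption we prove the following.

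- $F(n)$ is bounded above and below by constant multiples of $\sqrt{|n|}\log(2+|n|)$ (Theorem 3.6).
- For large $|n|$, every configuration with energy of this order has Burgers circuits through a cross-section of area at least $c|n|$ (Theorem 3.7).
- $F(n)$ is always the energy of finitely many minimizing clusters, one of which has size comparable to $n$ (Theorem 4.1).

Nothing is assumed about the competitors, which may contain voids, rotated grains, disclinations and dense dislocation networks. This creates two difficulties. The lattice orientation is defined only up to the point group, so the rigidity estimate for incompatible fields [5] does not apply directly. We combine the rigidity theorem of [9] with a Hardy inequality instead. In addition, the energy controls only the symmetric part of the strain. We express $n$ through integer winding numbers that involve only this part, and prove an isoperimetric inequality for them with a logarithmic gain.

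Several ideas are borrowed. Local lattice charts appear in [16, 20]. Estimating a degree through the set where a phase difference is large, and estimating that set by a maximal function, come from [3, 18]. The logarithmic cost of integer-valued functions is central to [11]. The existence proof uses concentration-compactness [15].

The paper is arranged as follows. In §2 we set up the model and define Burgers vectors. In §3 we prove the energy law and the formation of loops. In §4 we treat existence, stability and truncation, and verify the assumptions for face-centred cubic crystals. Open questions are listed in §5. The charts are constructed in Appendix A.

## 2. Formulation

We describe the atomistic model in §2.1, its continuum description in §2.2, and the far field in §2.3. Constants $c,C>0$ depend only on the lattice and the potential unless stated otherwise.

### 2.1. Atomistic model

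#### 2.1.1. Lattice and configurations

Let $\Lambda=\mathsf A\mathbb Z^3$, where $\mathsf A$ has columns $a_1,a_2,a_3$ and $\det\mathsf A>0$. Let $\mathcal P\subset SO(3)$ be the finite group of rotations preserving $\Lambda$. Let $G$ be the group of maps $z\mapsto Pz+\lambda$ with $P\in\mathcal P$ and $\lambda\in\Lambda$.

Fix $0<s_0\le s_1$, with $s_1$ smaller than the length of every nonzero lattice vector. A *configuration* is an $s_0$-separated set $X\subset\mathbb R^3$. Configurations form a sequentially compact space under local (Kuratowski) convergence. A *compact perturbation* is a configuration that equals $\Lambda$ outside a bounded set.

Let $r>0$ not be the length of a lattice vector. A *labelling* at $x\in X$ is a bijection $y:\Lambda\cap B_r\to X\cap B_r(x)$ with $y(0)=x$. Its *error* is
$$\min_{Q\in SO(3)}\max_\lambda|y(\lambda)-x-Q\lambda|.$$
The *distortion* $d_r(x)$ is the least error of a labelling, truncated at $1$. It equals $1$ if there is no labelling.

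#### 2.1.2. Interaction potential

Each atom has a site energy $V(x;X)\in\mathbb R\cup\{+\infty\}$. For compact perturbations we put $E(X)=\sum_{x\in X}V(x;X)$. We assume the following.

**(V1)** $V(x;X)$ depends only on $X\cap B_{r_{\rm cut}}(x)$. It is invariant under isometries, lower semicontinuous, and uniformly bounded on $s_1$-separated configurations.

**(V2)** If all site energies of $X$ are finite, then no two atoms are at distance exactly $s_0$, and each site energy is a smooth function of the atomic positions near $X$. The Cauchy–Born density $W(\mathsf F)=V(0;\mathsf F\Lambda)/\det\mathsf A$ satisfies $W(\mathsf I)=0$ and $\partial W(\mathsf I)=0$.

**(V3)** For each $r$ as above there is $c_r>0$ such that every compact perturbation satisfies
$$E(X)\ge c_r\sum_{x\in X}d_r(x)^2 .$$

In (V2), the cohesive energy has been subtracted and the lattice is stress free. Assumption (V3) is quantitative crystallization. Individual site energies need not be nonnegative. Examples are given in §4.4.

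#### 2.1.3. The variational problem

Let $\Lambda_n$ be $\Lambda$ with $n$ points added if $n\ge0$, or $|n|$ points removed if $n<0$. As in [7, 21], let $Du$ denote the finite differences of $u:\Lambda_n\to\mathbb R^3$ over a finite range that connects $\Lambda_n$. Let $\mathscr U^{1,2}$ be the space of $u$ with $Du\in\ell^2$ and $u\to0$ at infinity. Then $\|u\|_{\ell^6}\le C_n\|Du\|_{\ell^2}$.

Write $X_u=\{\ell+u(\ell):\ell\in\Lambda_n\}$. Let $\chi_R=\chi(\cdot/R)$, where $\chi$ is a smooth cutoff that equals $1$ on $B_1$ and vanishes outside $B_2$. Define
$$\mathscr E^{\rm a}(u)=\lim_{R\to\infty}E(X_{\chi_Ru}),$$
with the value $+\infty$ if the positions are not $s_0$-separated.

The limit exists. Indeed, when two truncations are compared, the linear terms in the Taylor expansion of $V$ telescope. The remainder is controlled by
$$\sum_{|\ell|>R/2}|Du|^2+R^{-2}\sum_{R/2<|\ell|<3R}|u|^2\longrightarrow0 .\tag{2.1}$$

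The *formation energy* is
$$F(n)=\inf\{\mathscr E^{\rm a}(u):u\in\mathscr U^{1,2}\}.\tag{2.2}$$
This is the atomistic problem of [7, 21] without applied strain, read as a global minimization. It does not depend on the choice of $\Lambda_n$, because finitely many atoms can be relabelled.

Let $F_R(n)$ be the least energy of configurations that equal $\Lambda$ outside $\overline B_R$ and have $n$ more atoms than $\Lambda$ in $\overline B_R$. Then $F_R(n)\downarrow F(n)$. Placing two compact perturbations far apart gives
$$F(n+n')\le F(n)+F(n').\tag{2.3}$$

### 2.2. Continuum description and Burgers vectors

Fix a large $r_0\ge r_{\rm cut}+2+2\,{\rm diam}(\mathsf A[0,1]^3)$. Fix $r_*\ge20r_0$ which is not a lattice length, and then a small $\delta>0$. Write $d=d_{r_*}$. An atom is *regular* if $d(x)\le\delta$, and is a *core atom* otherwise. Let $\mathcal D$ be the set of core atoms, and let
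$$\Omega=\{x\in\mathbb R^3:{\rm dist}(x,\mathcal D)>r_*\}.$$
For compact perturbations, (V3) gives $\#\mathcal D\le CE(X)$.

**Lemma 2.1.** *Every labelling $y$ at $x$ with error at most $\delta$ determines a smooth orientation-preserving embedding $\Phi:B_{3r_0}(x)\to\mathbb R^3$, called a chart. The following hold.*

1. *$\Phi^{-1}(\Lambda)=X\cap B_{3r_0}(x)$, and $\Phi=y^{-1}$ on this set. If $y$ is within $\eta\le\delta$ of a rigid motion, then $\Phi$ is within $C\eta$ of the inverse motion in $C^2$.*
2. *For two such labellings $y,y'$ at atoms with $|x-x'|<6r_0$, there is $g\in G$ such that $y=y'\circ g$ on $\Lambda\cap B_{6r_0}$, and $\Phi'=g\circ\Phi$ on the common domain.*
3. *In each component of $\Omega$, either every point or no point is at distance less than $r_0$ from an atom.*

We call the two kinds of component *crystalline* and *void*. Let $\Omega_c$ be the union of the crystalline components.

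By part 2, a chart can be continued along every path in $\Omega_c$. On a simply connected open subset this gives a single-valued local diffeomorphism $\Phi$. Around a closed circuit, $\Phi$ returns as $g\circ\Phi$ for some $g\in G$. If $g$ is the translation by $b$, then $b$ is the *Burgers vector* of the circuit.

For $X=X_u$, the exterior of a large ball is crystalline and simply connected. A straight line in $\Omega_c$ can therefore be closed through this exterior, and the result does not depend on the closing arc. We call the line a *Burgers line* if the circuit has a nonzero Burgers vector. Since $\mathcal D$ is finite, this is the atomistic meaning of passing through a dislocation loop.

### 2.3. The far field

Let $B$ be a ball whose boundary lies in $\Omega_c$ and contains no atom. Then $\Phi$ is single valued near $\partial B$, and we define the *excess*
$$n(X;B)=\#(X\cap B)-\sum_{\lambda\in\Lambda}\deg(\Phi|_{\partial B},\lambda).$$
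This does not depend on the initial chart.

The degree of an orientation-preserving local diffeomorphism counts preimages. Hence, if $B_i\subset B$ are such balls with disjoint closures and $\overline B\setminus\bigcup B_i\subset\Omega_c$, then
$$n(X;B)=\sum_i n(X;B_i).\tag{2.4}$$
We write $n(X)$ for the common value on large balls. If $n(X)\ne0$, then $\mathcal D\neq\emptyset$.

**Lemma 2.2.** *If $u\in\mathscr U^{1,2}(\Lambda_n)$ has $s_0$-separated positions, then $n(X_u)=n$. Conversely, let $X$ be crystalline outside a ball, with $\sum d(x)^2<\infty$. Then, after a rigid motion, $X=X_u$ for some $u\in\mathscr U^{1,2}(\Lambda_{n(X)})$.*

*Proof.* We use the rigidity theorem [9]. On a bounded Lipschitz domain, every $H^1$ map $\Phi$ admits a rotation $Q$ with
$$\|\nabla\Phi-Q\|_{L^2}\le C\|{\rm dist}(\nabla\Phi,SO(3))\|_{L^2},\tag{2.5}$$
and $C$ is invariant under dilation of the domain.

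For the converse, apply (2.5) on the shells $2^k<|x|<2^{k+2}$. This gives rotations $Q_k$ with squared errors $e_k$, where $\sum e_k<\infty$. On the overlaps we get
$$|Q_{k+1}-Q_k|\le C2^{-3k/2}(e_k+e_{k+1})^{1/2}.$$
Thus $Q_k\to Q$, and $\sum2^{3k}|Q_k-Q|^2<\infty$ by Young's convolution inequality. It follows that $\nabla\Phi-Q\in L^2$ near infinity. By Sobolev's inequality, $\Phi-Qx$ differs from a constant by an $L^6$ function.

Since $\nabla\Phi$ and $\nabla^2\Phi$ are bounded, after a rigid motion $\Phi-x\to0$ in $C^1$ at infinity. So $\Phi$ is a diffeomorphism between neighbourhoods of infinity, and it labels the distant atoms by distant lattice points. The resulting displacement has $Du\in\ell^2$. Indeed, the local supremum of $|\nabla\Phi-\mathsf I|$ is bounded by a multiple of its local $L^2$ norm plus the nearby distortions.

On a large sphere, the degree at $\lambda$ is $0$ if $\lambda$ labels an exterior atom, and is $1$ otherwise. Hence $n(X)$ is the number of unlabelled atoms minus the number of unused labels. The labelling therefore extends to $\Lambda_{n(X)}$.

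For $X=X_u$, the given labels produce charts with $\Phi-x\to0$ in $C^1$. The same count gives $n(X_u)=n$. ∎

## 3. Energy Analysis

We bound the lattice rotation in §3.1 and express the excess through winding numbers in §3.2. These are estimated in §3.3. We construct a loop in §3.4 and collect the main results in §3.5.

In §§3.1–3.2, $X$ is a compact perturbation with excess $n\neq0$ and energy $E<\infty$. In particular $1\le\#\mathcal D\le CE$.

### 3.1. Rigidity estimate

On $\Omega_c$ define the misorientation and the strain by
$$\theta=\min\{1,{\rm dist}(\nabla\Phi,\mathcal P)\},\qquad \sigma={\rm dist}(\nabla\Phi,SO(3))+|\nabla^2\Phi| .$$
Both are independent of the chart. Outside $\Omega_c$ put $\theta=1$ and $\sigma=0$. Both functions have compact support.

For a fixed radius $r_1$, chosen in §3.2, write $f^\sharp(x)=\sup_{B_{r_1}(x)}|f|$.

**Lemma 3.1.** *We have*
$$\int(\sigma^\sharp)^2\le CE,\qquad\int(\theta^\sharp)^2\le CE^{5/3}.$$
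*The same bounds hold for sums over any uniformly separated set, with constants depending on the separation.*

*Proof.* The bounds for $\sigma^\sharp$ follow from Lemma 2.1 and (V3).

Let $N=\#\mathcal D$ and $\tau=\max\{{\rm dist}(\cdot,\mathcal D),2r_*\}$. Since $\tau$ is $1$-Lipschitz, there is a Whitney cover of $\mathbb R^3$ by balls $B_i$, with centres $x_i$ and radii $\tau(x_i)/20$, that has the following properties. The balls $4B_i$ have bounded overlap, and every $B_j$ meeting $B_i$ lies in $4B_i$. There is a subordinate partition of unity $\eta_i$ with $|\nabla\eta_i|\le C/\tau$.

If ${\rm dist}(x_i,\mathcal D)>2r_*$, then $4B_i\subset\Omega$, and
$$\min_{t\in\mathbb R}\int_{4B_i}|\theta-t|^2\le C\int_{4B_i}\sigma^2 .$$
In a void component this holds because $\theta=1$. In a crystalline component it follows from (2.5), since $\theta$ is a $1$-Lipschitz function of $\nabla\Phi$. There are at most $CN$ other balls, all of bounded radius.

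Let $\theta_i$ be the mean of $\theta$ on $B_i$, and put $\tilde\theta=\sum\eta_i\theta_i$. Summing the local estimates gives
$$\int|\theta-\tilde\theta|^2+\int\tau^2|\nabla\tilde\theta|^2\le CE.\tag{3.1}$$

The set $\{\tau<t\}$ has volume at most $N|B_t|$. So the symmetric decreasing rearrangement of $\tau^{-2}$ is at most $N^{2/3}|x|^{-2}$. The Hardy–Littlewood, Hardy and Pólya–Szegő inequalities yield
$$\int f^2\tau^{-2}\le4N^{2/3}\int|\nabla f|^2\qquad\text{for } f\in\dot H^1(\mathbb R^3).$$
Let $\psi$ be the Newtonian potential with $-\Delta\psi=\tilde\theta$, and take $f=|\nabla\psi|$. Since $\|\nabla^2\psi\|_2=\|\tilde\theta\|_2$,
$$\|\tilde\theta\|_2^2=\int\nabla\tilde\theta\cdot\nabla\psi\le2N^{1/3}\|\tau\nabla\tilde\theta\|_2\,\|\tilde\theta\|_2 .$$
Together with (3.1), this gives $\int\theta^2\le CN^{2/3}E\le CE^{5/3}$.

Finally, if $B_{r_1}(x)\subset\Omega$, then $\theta^\sharp(x)\le C\|\theta\|_{L^2(B_{r_1}(x))}+C\sigma^\sharp(x)$. Every other point lies within $r_1+r_*$ of a core atom, and $\theta^\sharp\le1$ there. Integration or summation completes the proof. ∎

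### 3.2. Winding numbers

Let $\Lambda^*=\mathsf A^{-T}\mathbb Z^3$ be the dual lattice, with basis $k_1,k_2,k_3$. Let $\mathcal K$ be the set of its nonzero vectors with coordinates in $\{0,1,2\}$. Let $\mathcal K_0$ consist of the six vectors $k_i$ and $k_i+k_j$, $i<j$. We take $r_1=2r_0+\max_{\mathcal K}|\kappa|$.

Fix $\theta_0\in(0,1)$ so small that the $\theta_0$-neighbourhoods of the elements of $\mathcal P$ are disjoint, and $\theta_0|\kappa|^2<1/2$ on $\mathcal K$. On the open set $\Omega_g=\{\theta<\theta_0\}$ we use only charts with $|\nabla\Phi-\mathsf I|=\theta$. These are unique up to lattice translations. Hence
$$\beta=\nabla\Phi-\mathsf I,\qquad \omega_\kappa=\kappa\cdot(\Phi(x)-x)\in\mathbb R/\mathbb Z\quad(\kappa\in\Lambda^*)$$
are well defined on $\Omega_g$. We extend them by zero. Then $\omega_{\kappa+\kappa'}=\omega_\kappa+\omega_{\kappa'}$ everywhere.

Write $\Delta_pf=f(\cdot+p)-f$. Let $\gamma_\kappa(x)\in(-\frac12,\frac12]$ represent $\Delta_\kappa\omega_\kappa(x)$. If $\kappa\in\mathcal K$ and $\theta^\sharp(x)<\theta_0$, then
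$$\gamma_\kappa(x)=\int_0^1\kappa\cdot\beta(x+t\kappa)\kappa\,dt .\tag{3.2}$$
Only the symmetric part of $\beta$ appears, and $|{\rm sym}\,\beta|\le\sigma+C\theta^2$. Where $\theta^\sharp\ge\theta_0$ we use $|\gamma_\kappa|\le\frac12$. Thus, everywhere,
$$|\gamma_\kappa|\le C\sigma^\sharp+C(\theta^\sharp)^2\qquad(\kappa\in\mathcal K).\tag{3.3}$$

The *winding number* of the row $x+\mathbb Z\kappa$ is
$$w_\kappa(x)=\sum_{i\in\mathbb Z}\gamma_\kappa(x+i\kappa).$$
It is an integer, because $\omega_\kappa$ has compact support.

**Lemma 3.2.** *Let $\mathcal C$ be a unit cell of $\Lambda^*$. For $x_0\in\mathcal C$, let $\|w_\kappa\|_{1,x_0}$ be the sum of $|w_\kappa|$ over the $\kappa$-rows of $x_0+\Lambda^*$. Then*
$$|n|\le C\sum_{\kappa\in\mathcal K_0}\int_{\mathcal C}\|w_\kappa\|_{1,x_0}\,dx_0+CE^{5/3}.$$

*Proof.* To each atom with $B_{r_0}(x)\subset\Omega_g$ assign the cell $\Phi^{-1}(\Phi(x)+\mathsf A[0,1)^3)$. The integral of $\det\nabla\Phi$ over a cell is $\det\mathsf A$. The cells are disjoint, because overlapping charts differ by lattice translations. They cover $\{\theta^\sharp<\theta_0\}$.

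By Lemma 3.1, both the uncovered volume and the number of atoms without a cell are $O(E^{5/3})$. Comparing $X$ with $\Lambda$ in a large union of lattice cells therefore gives
$$n\det\mathsf A=\int_{\Omega_g}(\det\nabla\Phi-1)+O(E^{5/3})=\int{\rm tr}\,\beta+O(E^{5/3}).$$

The six matrices $\kappa\otimes\kappa$, $\kappa\in\mathcal K_0$, span the symmetric matrices. So ${\rm tr}\,\beta$ is a fixed linear combination of the quantities $\kappa\cdot\beta\kappa$. By (3.2) and Lemma 3.1,
$$\int\kappa\cdot\beta\kappa=\int\gamma_\kappa+O(E^{5/3}).$$
Finally, $\int\gamma_\kappa=\int_{\mathcal C}\sum_{x\in x_0+\Lambda^*}\gamma_\kappa(x)\,dx_0$, and the inner sum is the sum of $w_\kappa$ over the rows. ∎

### 3.3. A logarithmic isoperimetric inequality

The next statement is purely discrete. All functions in it are defined on one translate of $\Lambda^*$.

**Proposition 3.3.** *Let $\omega_\kappa$, $\kappa\in\Lambda^*$, be finitely supported $\mathbb R/\mathbb Z$-valued functions, additive in $\kappa$. Define $\gamma_\kappa$ and $w_\kappa$ as above. Suppose that $\bar E\ge2$ and that there are $f,g\ge0$ with*
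$$|\gamma_\kappa|\le f+g\quad(\kappa\in\mathcal K),\qquad\|f\|_2^2\le\bar E,\qquad\|g\|_1\le\bar E^{5/3}.$$
*Then for each $\kappa\in\mathcal K_0$ there is a set $Z$ of $\kappa$-rows such that*
$$\sum_Z|w_\kappa|^{3/2}\le C\Big(\frac{\bar E}{\log\bar E}\Big)^2,\qquad\sum_{Z^c}|w_\kappa|\le C\bar E^{11/6}.\tag{3.4}$$
*In particular, since $w_\kappa$ is integer valued, $\sum|w_\kappa|\le C(\bar E/\log\bar E)^2$.*

*Proof.* Choose $a,a'\in\{k_1,k_2,k_3\}$ so that $\kappa,a,a'$ is a basis of $\Lambda^*$. Then $\kappa+a$ and $\kappa+a'$ belong to $\mathcal K$. We regard $w=w_\kappa$ as a function on $\mathbb Za+\mathbb Za'\cong\mathbb Z^2$, and take its norms there.

**Step 1: second differences of the phase.** For an integer $t\ge1$ put $\Theta_t=\Delta_{ta}\Delta_{t(\kappa+a)}\omega_\kappa$. Since $\omega_\kappa=\omega_{\kappa+a}-\omega_a$,
$$\Theta_t=\Delta_{ta}\big[\Delta_{t(\kappa+a)}\omega_{\kappa+a}\big]-\Delta_{t(\kappa+a)}\big[\Delta_{ta}\omega_a\big].$$
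Modulo $1$, this is a signed sum of four terms. Each term is a sum of $t$ consecutive values of $\gamma_a$ or $\gamma_{\kappa+a}$, taken in its own direction.

Let $S_t=\{{\rm dist}(\Theta_t,\mathbb Z)>1/8\}$. On $S_t$, one of the corresponding sums of $f$ or $g$ exceeds $1/64$. Let $Mf$ be the larger of the one-dimensional maximal functions of $f$ in the directions $a$ and $\kappa+a$. Then
$$\#S_t\le4\,\#\{Mf>1/(64t)\}+Ct\|g\|_1 .$$

Let $t_0\ge\bar E^{2/3}$ be any integer, and put $t_j=2^jt_0$. Summing geometric series and using the maximal theorem gives
$$\sum_{j\ge0}t_j^{-2}\,\#S_{t_j}\le C\|Mf\|_2^2+C\bar E^{5/3}/t_0\le C\bar E.\tag{3.5}$$

**Step 2: second differences of the winding number.** Put $h=\Delta_{ta}\Delta_{t(\kappa+a)}\gamma_\kappa$. Since $w$ is invariant under translation by $\kappa$, the sum of $h$ along a row is the integer $\Delta_{ta}^2w$. The partial sums $H(x)=\sum_{i<0}h(x+i\kappa)$ satisfy $H=\Theta_t$ modulo $1$.

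Let $\Psi:\mathbb R\to\mathbb R$ be $2$-Lipschitz, with $\Psi(s+1)=\Psi(s)+1$ and $\Psi=0$ on $[-\frac14,\frac14]$. Then $\Delta^2_{ta}w$ is also the row sum of $\Psi(H+h)-\Psi(H)$. This difference is at most $2|h|$ in modulus. It vanishes unless $x\in S_t$ or $|h|>1/8$. Therefore
$$\|\Delta_{ta}^2w\|_1\le2\sum_{S_t}|h|+16\sum h^2 .$$

Since $|\gamma_\kappa|\le\frac12$, we have $\gamma_\kappa^2\le2f^2+2g$. Hence $\sum h^2\le C\bar E^{5/3}$. With $p$ ranging over $0,\ a,\ \kappa+a,\ \kappa+2a$, we obtain
$$\|\Delta_{ta}^2w\|_1\le2\sum_p\sum_{S_t+tp}f+C\bar E^{5/3}.$$

For any sets $A_j$ we have the pointwise bound $(\sum_jt_j^{-1}1_{A_j})^2\le4\sum_jt_j^{-2}1_{A_j}$. Apply it with $A_j=S_{t_j}+t_jp$. The Cauchy–Schwarz inequality and (3.5) then show that
$$q:=\sum_{j\ge0}t_j^{-1}|\Delta_{t_ja}^2w|\qquad\text{satisfies}\qquad\|q\|_1\le C\bar E.\tag{3.6}$$

**Step 3: integrality.** The identity $\Delta_{2ta}=2\Delta_{ta}+\Delta_{ta}^2$ gives
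$$\frac{\Delta_{ta}w}{t}-\frac{\Delta_{2ta}w}{2t}=-\frac{\Delta_{ta}^2w}{2t}.$$
Since $w$ is bounded, summation over the scales yields $|\Delta_{t_ja}w|\le t_jq$ pointwise. As $t_0$ was arbitrary,
$$\|\Delta_{ta}w\|_1\le Ct\bar E\qquad\text{for every integer }t\ge\bar E^{2/3}.\tag{3.7}$$

The integer $\Delta_{t_ja}w$ vanishes where $t_jq<1$. Put $v=|w|^{3/4}$, so that $|\Delta_pv|\le|\Delta_pw|^{3/4}$. Then, pointwise,
$$\sum_jt_j^{-1}|\Delta_{t_ja}v|\le\sum_{t_jq\ge1}t_j^{-1/4}q^{3/4}\le Cq .$$

Now take $t_0=\lceil\bar E^{2/3}\rceil$, $J=\lceil\frac16\log_2\bar E\rceil$ and $T=t_J\le C\bar E^{5/6}$. By the triangle inequality, $t_j^{-1}\|\Delta_{t_ja}v\|_1$ is nonincreasing in $j$. So (3.6) gives
$$T^{-1}\|\Delta_{Ta}v\|_1\le C\bar E/\log\bar E.\tag{3.8}$$
Estimates (3.7) and (3.8) also hold with $a'$ in place of $a$.

**Step 4: averaging.** Let $\bar v$ be the average of $v(\cdot+p)$ over $p=ia+i'a'$ with $0\le i,i'<T$. By (3.8), both $\|\Delta_a\bar v\|_1$ and $\|\Delta_{a'}\bar v\|_1$ are at most $C\bar E/\log\bar E$. The Sobolev inequality on $\mathbb Z^2$ gives
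$$\|\bar v\|_2^2\le\|\Delta_a\bar v\|_1\|\Delta_{a'}\bar v\|_1\le C(\bar E/\log\bar E)^2 .$$
This proves the first bound in (3.4) for $Z=\{v\le2\bar v\}$.

At a point outside $Z$, at least one third of the shifts $p$ satisfy $v(\cdot+p)\le\frac34v$. For these shifts $|\Delta_pw|\ge c|w|$. Hence $\sum_{Z^c}|w|\le C\max_p\|\Delta_pw\|_1$. Each integer in $[0,T)$ is a difference of two integers in $[T,2T)$. So (3.7) bounds this maximum by $CT\bar E\le C\bar E^{11/6}$. ∎

### 3.4. Upper bound

We first show that the linear terms of a stress-free energy cancel, even in the presence of dislocations.

**Lemma 3.4.** *Let $U$ be an isometry-invariant site energy of range $r_{\rm cut}$ that is smooth on regular environments, vanishes on $\Lambda$, and has zero Cauchy–Born stress there. Then every compact perturbation satisfies*
$$\Big|\sum_xU(x;X)\Big|\le C\Big(\sup_x|U(x;X)|+\|U\|_{C^2}\Big)\sum_xd(x)^2,$$
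*where the $C^2$ norm is taken over regular environments.*

*Proof.* Normalize the bracket to be $1$. Call two lattice points a *bond* if they differ by $\pm a_i$ or by $a_i-a_j$ with $i\ne j$. The bonds are the edges of a tiling by tetrahedra and affine images of regular octahedra. Each tile is infinitesimally rigid. The union $\Pi\subset B_{r_0}$ of the tiles meeting $B_{r_{\rm cut}+1}$ is connected through triangular faces, so it is infinitesimally rigid too.

The differential of $U$ at $\Lambda$ annihilates infinitesimal rigid motions. It is therefore a linear combination of the differentials of the bond lengths in $\Pi$. For an optimal labelling $y$ at a regular atom, rotation invariance and Taylor's formula give
$$U(x;X)=\sum_{e\subset\Pi}c_e\big(|y(e)|-|e|\big)+O(d(x)^2),\tag{3.9}$$
where $|y(e)|$ is the deformed length of $e$.

Zero stress means that $\sum c_e\,e\otimes e/|e|=0$. The dyads of the six bond directions are linearly independent. Hence the $c_e$ in each direction sum to zero.

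Average (3.9) over the labellings $y\circ P$, $P\in\mathcal P$, and sum over the regular atoms. Consider a pair of atoms at distance more than $r_*$ from $\mathcal D$, and identify its neighbourhood with a piece of $\Lambda$. By Lemma 2.1, the labellings at nearby atoms become the maps $\lambda\mapsto\ell+P\lambda$. For fixed $P$, each bond $e\subset\Pi$ for which $Pe$ is a translate of the pair contributes for exactly one $\ell$. The total coefficient of the pair is thus zero.

The remaining pairs and the core atoms contribute $O(\#\mathcal D)$. ∎

Write $\mathsf m(n)=\sqrt{|n|}\log(2+|n|)$.

**Lemma 3.5.** *For $n\neq0$ and $R\ge C\sqrt{|n|}$ we have $F_R(n)\le C\mathsf m(n)$.*

*Proof.* Use lattice coordinates $\mathsf A^{-1}x=(\xi',\xi_3)$. For large $m$ put $t=m-|\xi'|$, and let $\Gamma$ be the closed curve $\{t=0,\ \xi_3=0\}$. Define $\vartheta$, with values in $\mathbb R/\mathbb Z$, by
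$$\vartheta=\frac12+\frac{\xi_3}{2t}\quad\text{if }|\xi_3|<t,\qquad\vartheta=0\quad\text{otherwise}.$$
It is locally Lipschitz off $\Gamma$, with $|\nabla\vartheta|\le C/{\rm dist}(x,\Gamma)$. For a large fixed $r_2$ put
$$X^\pm=\{x:{\rm dist}(x,\Gamma)\ge r_2,\ x\pm\vartheta(x)a_3\in\Lambda\}.$$

Near each atom, $x\mapsto x\pm\vartheta a_3$ lifts to a small Lipschitz perturbation of the identity. Hence $X^\pm$ is $s_1$-separated. Away from the removed tube, the inverse of this map is a labelling with error at most $C/{\rm dist}(x,\Gamma)$. Also $X^\pm=\Lambda$ outside $B_{Cm}$. It follows that $\sum d(x)^2\le Cm\log m$.

The atoms lie on the lines $\xi'\in\mathbb Z^2$. A line with $t\ge C$ gains exactly $\pm1$ atom. A line with $t\le-C$ is unchanged. On each of the $O(m)$ other lines the number of atoms changes by $O(1)$. So the excess is $\pm\pi m^2+O(m)$.

For large $|n|$, choose the sign and $m$ so that the excess lies in $[n,n+C\sqrt{|n|}]$. Then delete the surplus atoms. Each deletion changes $\sum d^2$ by $O(1)$. For bounded $|n|$, delete atoms from one fixed $X^+$. Lemma 3.4 and (V1) give the energy bound. ∎

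### 3.5. Main results

**Theorem 3.6 (formation energy).** *Assume (V1)–(V3). For every integer $n\ne0$,*
$$c\sqrt{|n|}\log(2+|n|)\le F(n)\le C\sqrt{|n|}\log(2+|n|).$$

*Proof.* The upper bound is Lemma 3.5. For the lower bound it suffices to consider a compact perturbation with excess $n$ and energy $E<\infty$. Recall that $E\ge c$.

By (3.3) and Lemma 3.1, Proposition 3.3 applies on every translate of $\Lambda^*$, with $f=C\sigma^\sharp$, $g=C(\theta^\sharp)^2$ and $\bar E=CE\ge2$. Lemma 3.2 gives $|n|\le C(\bar E/\log\bar E)^2$. This implies first that $\log\bar E\ge c\log(2+|n|)$, and then that $\bar E\ge c\,\mathsf m(n)$. ∎

**Theorem 3.7 (formation of loops).** *Assume (V1)–(V3) and let $M\ge1$. There is $n_0(M)$ with the following property. If $|n|\ge n_0$ and $u\in\mathscr U^{1,2}(\Lambda_n)$ satisfies $\mathscr E^{\rm a}(u)\le M\mathsf m(n)$, then:*

1. *$X_u$ has at most $CM\sqrt{|n|}\log|n|$ core atoms.*
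2. *For some $\kappa\in\mathcal K_0$, the Burgers lines parallel to $\kappa$ whose Burgers vector satisfies $\kappa\cdot b\ne0$ fill a cross-section of area at least $cM^{-4}|n|$.*

*Proof.* Truncation at a sufficiently large radius changes the energy by less than $1$. It preserves the core atoms. It also preserves the Burgers lines, because their circuits can be closed inside a fixed ball. So we may assume that $X_u$ is a compact perturbation. Part 1 then follows from (V3).

Apply Proposition 3.3 with $\bar E=CM\mathsf m(n)$. Then $(\bar E/\log\bar E)^2\le CM^2|n|$ and $\bar E^{11/6}=o(|n|)$. By Lemma 3.2, some $\kappa\in\mathcal K_0$ satisfies
$$\int_{\mathcal C}\|w_\kappa\|_{1,x_0}\,dx_0\ge c|n|.$$
Let $N(x_0)$ be the number of rows of $x_0+\Lambda^*$ with $w_\kappa\neq0$. Hölder's inequality and (3.4) give
$$\|w_\kappa\|_{1,x_0}\le CN(x_0)^{1/3}(M^2|n|)^{2/3}+o(|n|).$$
By Jensen's inequality, $\int_{\mathcal C}N\ge cM^{-4}|n|$.

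By Lemma 3.1, only $O(\bar E^{5/3})=o(|n|)$ rows contain a point with $\theta^\sharp\ge\theta_0$. The line through any other row lies in $\Omega_g$. Along such a line, the chart $\Phi(x)=x$ at one end continues to $x+b$ at the other end, with $b\in\Lambda$. By (3.2), $w_\kappa=\kappa\cdot b$.

For any measurable family of lines parallel to $\kappa$, the number of its rows in $x_0+\Lambda^*$, integrated over $\mathcal C$, equals $|\kappa|$ times its cross-sectional area. This proves part 2. ∎

**Remark 3.8.** Suppose an a/c scheme describes its continuum region as a small-strain deformation of a fixed reference lattice. Circuits in that region have no Burgers vector. To represent a configuration covered by Theorem 3.7, the atomistic region must therefore intercept a cross-section of area $c|n|$, although only $O(\sqrt{|n|}\log|n|)$ atoms have a non-crystalline environment.

## 4. Existence, Stability and Truncation

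We now turn to the minimizers of (2.2) and their approximation. Assumptions (V1)–(V3) are in force in §§4.1–4.3.

### 4.1. Existence

**Theorem 4.1.** *For every $n\neq0$ there are finitely many nonzero integers $n_i$ such that each $F(n_i)$ is attained in $\mathscr U^{1,2}(\Lambda_{n_i})$, and*
$$n=\sum_in_i,\qquad F(n)=\sum_iF(n_i).$$
*One of them satisfies $c\le n_i/n\le C$.*

*Consequently, (2.2) has a global minimizer for some $n$ of each sign in every range $N\le|n|\le CN$, $N\ge1$. These minimizers are equilibria. For large $N$ they contain dislocation loops in the sense of Theorem 3.7.*

*Proof.* Take compact perturbations $X_j$ with excess $n$ and $E(X_j)\to F(n)$. Their numbers of core atoms are bounded. After passing to a subsequence, all core atoms lie within a fixed distance of finitely many points $z_j^i$ whose mutual distances tend to infinity. The complement of fixed balls around these points is connected and unbounded, so it is crystalline.

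After a further subsequence, $X_j-z_j^i\to X^i$. Labellings at regular atoms converge along subsequences, and so do their charts. Hence $X^i$ is crystalline outside a ball and has $\sum d^2<\infty$. By Lemma 2.2, $X^i$ is a rigid image of $X_{u^i}$, where $u^i\in\mathscr U^{1,2}(\Lambda_{n_i})$ and $n_i=n(X^i)$.

On a large fixed sphere that contains no atom of $X^i$, the enclosed number of atoms and the degrees are eventually independent of $j$. So (2.4) gives $n=\sum n_i$.

Next we split the energy. Fix a large $R$. In the frame of $X^i$, label the atoms of $X_j$ near $z_j^i$ as $\ell+u_j^i(\ell)$ for $|\ell|<4R$, where $u_j^i\to u^i$. Form the inner configurations $X_{\chi_Ru_j^i}$. Form also one outer configuration $X_j^{\rm out}$, by replacing each of these pieces of $X_j$ with the points $\ell+(1-\chi_R)u_j^i(\ell)$, $\ell\in\Lambda$.

Away from the transition shells, each site energy of $X_j$ occurs in exactly one of the new configurations, and the other new site energies vanish. In the shells the linear Taylor terms cancel, because the two displacements add up to $u_j^i$. By (2.1),
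$$\limsup_{j\to\infty}\Big|E(X_j)-E(X_j^{\rm out})-\sum_iE(X_{\chi_Ru_j^i})\Big|\longrightarrow0\qquad(R\to\infty).$$

By (V3), $E(X_j^{\rm out})\ge0$. Letting $j\to\infty$, using lower semicontinuity, and then letting $R\to\infty$ gives $\sum\mathscr E^{\rm a}(u^i)\le F(n)$. With (2.3),
$$F(n)\le\sum F(n_i)\le\sum\mathscr E^{\rm a}(u^i)\le F(n).$$
Thus each $u^i$ is a minimizer, and it is a critical point by (V2). Terms with $n_i=0$ can be dropped, since $F(0)=0$.

Let $n_1$ have the largest modulus among the $n_i$ with the sign of $n$. The function $\mathsf m(t)/t$ decreases for $t>0$. So Theorem 3.6 gives
$$|n|\,\frac{\mathsf m(n_1)}{|n_1|}\le\sum_i\mathsf m(n_i)\le C\mathsf m(n).$$
If $s=n/n_1\ge1$, this implies $\sqrt s\le C(1+\log s)$, and hence $s\le C$. The bound $\mathsf m(n_1)\le C\mathsf m(n)$ gives $|n_1|\le C|n|$. The remaining assertions follow from these bounds and Theorems 3.6 and 3.7. ∎

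### 4.2. Stability

As in [7, 21], an equilibrium is *strongly stable* if
$$\langle\delta^2\mathscr E^{\rm a}(u)v,v\rangle\ge c_0\|Dv\|_{\ell^2}^2\qquad\text{for all }v\in\mathscr U^{1,2}$$
with some $c_0>0$.

The perfect lattice has this property. Apply (V3) to a finitely supported displacement $tv$ and let $t\to0$. This bounds the Hessian below by $c\sum_\ell\sum_\mu|\mu\cdot\Delta_\mu v(\ell)|^2$, where $\mu$ ranges over the $a_i$ and $a_i+a_j$. At a frequency $k$, choose $i$ to maximize $s=|e^{{\rm i}k\cdot a_i}-1|$. For each $j\neq i$, one of $\mu=a_j$ and $\mu=a_i+a_j$ has $|e^{{\rm i}k\cdot\mu}-1|\ge s/2$. These two vectors and $a_i$ form a basis, so Plancherel's identity gives the claim.

**Theorem 4.2.** *Let $u$ minimize (2.2) for some $n\ne0$. There is a smooth, bounded, isometry-invariant site energy $U\ge0$ of finite range, vanishing near the perfect lattice, with the following property. For every $\varepsilon>0$, the potential $V+\varepsilon U$ satisfies (V1)–(V3) and has $u$ as a strongly stable global minimizer.*

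*Proof.* The Hessian $\mathsf H=\delta^2\mathscr E^{\rm a}(u)$ is bounded and nonnegative. Since $Du\to0$ and the lattice is stable, $\mathsf H$ is coercive on the displacements that vanish in a large ball. These form a closed subspace of finite codimension. Hence $\ker\mathsf H$ is finite dimensional, and every bounded form $\mathsf H'\ge\mathsf H$ with trivial kernel is coercive.

Let $x_0$ be a core atom of $X=X_u$. No nonzero element of $\mathscr U^{1,2}$ is an infinitesimal rigid motion of $X$. By finite dimensionality, there is $r'>r_*$ such that no nonzero element of $\ker\mathsf H$ is one on $X\cap B_{r'}(x_0)$.

Take a smooth radial bump $\psi$ supported in $B_{s_0/2}$, and a smooth compactly supported cutoff $\eta$ equal to $1$ on $[0,r']$. For an atom $x$ of a configuration $Y$ put
$$\Xi(x;Y)=\sum_{x'\in Y}\eta(|x'-x|)\,\psi(\cdot-(x'-x))\in L^2(\mathbb R^3).$$
The $O(3)$-orbit $\mathcal O$ of $\Xi(x_0;X)$ is a compact smooth submanifold of $L^2$. The squared distance to $\mathcal O$ is smooth near $\mathcal O$.

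As $|x|\to\infty$, $\Xi(x;X)$ tends to $\Xi(0;\Lambda)$, which is not in $\mathcal O$. Hence the positive values of ${\rm dist}(\Xi(x;X),\mathcal O)$ are bounded away from zero. Define $U=f({\rm dist}(\Xi,\mathcal O)^2)$, where $f\ge0$ is smooth on $[0,\infty)$, equals $t$ near $t=0$, and has sufficiently small support.

Then $U$ vanishes on $X$ and near $\Lambda$. So (V1)–(V3) persist, and $u$ remains a global minimizer. Each added site Hessian is nonnegative. The one at $x_0$ vanishes on $v$ only if $\delta\Xi[v]$ is tangent to $\mathcal O$. The bumps have disjoint supports, so this forces $v$ to be an infinitesimal rigid motion on $X\cap B_{r'}(x_0)$. The new Hessian therefore has trivial kernel. ∎

The perturbation depends on $u$. It changes neither the elastic constants nor the phonons of the crystal.

### 4.3. Truncation error

The rate $R^{-3}$ for the energy is proved in [7] near a given strongly stable equilibrium. For the global problem, neither stability nor attainment of $F(n)$ is needed.

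**Corollary 4.3.** *For every $n$ and all sufficiently large $R$,*
$$0\le F_R(n)-F(n)\le C_nR^{-3}.$$

*Proof.* We use the decay theorem of [7, §2.2]. It concerns smooth finite-range site potentials that are homogeneous and point symmetric outside a bounded set, with a stable homogeneous lattice. In 3D it states that every critical point in $\mathscr U^{1,2}$ satisfies $|Du(\ell)|\le C|\ell|^{-3}$ and $|u(\ell)|\le C|\ell|^{-2}$ for large $|\ell|$, with $C$ depending on $u$.

This applies to the minimizers $u^i$ of Theorem 4.1, after the site energies are cut off smoothly away from the environments that occur. Point symmetry follows from (V1), and lattice stability was shown in §4.2.

Since $u^i$ is critical, truncation at radius $r$ increases its energy by at most $C\|D(u^i-\chi_ru^i)\|_{\ell^2}^2\le C_nr^{-3}$. Take $r=c_nR$ and place the truncated clusters in separate balls inside $B_R$. ∎

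### 4.4. Model problem

We verify (V1)–(V3) for a family of face-centred cubic crystals. As in [8], a three-body term selects the stacking.

Let $\alpha>0$ be small. Let the pair potential $\phi$ be infinite on $(0,1-\alpha]$ and smooth on $(1-\alpha,\infty)$. Assume that it tends to infinity at $1-\alpha$, vanishes on $[1+\alpha,\infty)$, and has the unique minimum $\phi(1)=-1$, with $\phi''(1)>0$.

Let $\eta\ge0$ be a smooth cutoff that equals $1$ on $[0,1+\alpha]$ and vanishes beyond $1+2\alpha$. For any $K>0$ put $h(t)=Kt^2(t^2-\frac14)^2(t+1)^2$, and define
$$V_0(x;X)=6+\frac12\sum_{x'}\phi(|x'-x|)+\sum_{x'\neq x''}\eta(|x'-x|)\,\eta(|x''-x|)\,h(\cos\angle x'xx''),$$
where the sums run over atoms other than $x$.

**Proposition 4.4.** *Let $U$ be any smooth isometry-invariant site energy of finite range that is bounded together with its derivatives, for example a longer-range pair term plus an embedded atom term. For small $|\varepsilon|$ there are $a=1+O(\varepsilon)$ and $\mu=O(\varepsilon)$ such that $V=V_0+\varepsilon U-\mu$ satisfies (V1)–(V3) for the face-centred cubic lattice with nearest-neighbour distance $a$.*

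*Proof.* Take $s_0=1-\alpha$ and $s_1=1-\alpha/2$. Assumption (V1) and the smoothness in (V2) are immediate.

First let $\varepsilon=0$. The kissing number in three dimensions is twelve [19]. By compactness, for small $\alpha$ every atom has $N\le12$ neighbours within distance $1+\alpha$. Thus $V_0$ is a sum of nonnegative terms: $(12-N)/2$, the terms $(\phi+1)/2$ over the neighbours, and the angular terms.

Suppose that $V_0(x;X)\le t^2$ with $t$ small. Then $N=12$. The Gram matrix of the bond vectors is within $Ct$ of a matrix with unit diagonal and other entries in $\{\frac12,0,-\frac12,-1\}$. There are finitely many such matrices, so for small $t$ this one is itself the Gram matrix of twelve distinct vectors in $\mathbb R^3$.

After multiplication by $\sqrt2$, these vectors have squared length $2$ and integer inner products. They lie in a simply laced root system of rank at most three. The only one with at least twelve roots is $A_3$. Hence the neighbours of $x$ are within $Ct$ of a face-centred cubic neighbour shell.

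Two adjacent atoms share a tetrahedron, which determines both shells. So if $V_0\le t^2$ throughout a large fixed ball, the shells there agree up to $Ct$ and form a piece of the lattice up to $Ct$. There is no room for further atoms, since the covering radius is $1/\sqrt2<s_0$. This shows that
$$d_r(x)^2\le C_r\sum_{|x'-x|<C_r}V_0(x';X).$$
Summation gives (V3). Also $V_0\ge0$ vanishes on the lattice, so the stress is zero there.

For general $\varepsilon$, let $U(a)$ be the value of $U$ on the lattice with spacing $a$. Solve $6\phi'(a)+\varepsilon U'(a)=0$ by the implicit function theorem. Choose $\mu$ so that $V$ vanishes on this lattice. By cubic symmetry the stress is a multiple of the identity, so it vanishes too.

Subtract from $\phi$ the function $\phi(a)+1+\phi'(a)(r-a)$, multiplied by a fixed cutoff near $r=1$. The resulting $\phi_a$ has a unique nondegenerate minimum $-1$ at $a$. The corresponding site energy $V_a$ satisfies (V3) by the argument above, with a constant at radius $r_*$ that is uniform in $a$.

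The difference $V-V_a$ is $O(\varepsilon)$ in the norms of Lemma 3.4. It vanishes on the lattice and has zero stress. Therefore
$$\Big|\sum(V-V_a)\Big|\le C|\varepsilon|\sum d^2\le\frac12\sum V_a$$
for small $|\varepsilon|$, which proves (V3) for $V$. ∎

## 5. Conclusion

Under quantitative crystallization, the atomistic problem for $n$ point defects in 3D has energy of order $\sqrt{|n|}\log|n|$. Its large minimizers contain dislocation loops, although no slip was built into the model. After a small change of the potential, these minimizers satisfy the strong stability hypothesis of a/c error analysis.

Several questions remain open. We have not identified a limit of $F(n)/\mathsf m(n)$, nor shown that a minimizer has a single loop. Theorem 4.1 allows clusters to separate for some values of $n$. Strong stability is proved only after perturbing the potential. Applied loads and infinite-range interactions are not covered.

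For adaptive computation, Remark 3.8 points to schemes that change the reference connectivity as the defect evolves. Such schemes could keep the atomistic region near the dislocation line, without resolving the whole surface that it bounds.

## Appendix A. Construction of the charts

We prove Lemma 2.1.

**Interpolation.** Mollify the trilinear nodal basis function of $\Lambda$ with an even kernel, obtaining $\zeta_1$. Its lattice translates reproduce affine functions. Let $\psi$ be a smooth bump with $\psi(0)=1$ that vanishes at all other lattice points, and put
$$\zeta_2=\zeta_1+\sum_{\lambda\in\Lambda}(\delta_{\lambda0}-\zeta_1(\lambda))\,\psi(\cdot-\lambda).$$
The correction annihilates affine data, and $\zeta_2(\lambda)=\delta_{\lambda0}$. Average $\zeta_2$ over $\mathcal P$ to obtain $\zeta$.

The operator $Iy=\sum_\lambda y(\lambda)\zeta(\cdot-\lambda)$ interpolates $y$ and reproduces affine maps. It satisfies $I(y\circ g)=(Iy)\circ g$ for $g\in G$. Choose $r_0$ so large that ${\rm supp}\,\zeta\subset B_{r_0}$.

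**Part 1.** If $y$ is within $\eta\le\delta$ of a rigid motion, then $Iy$ is within $C\eta$ of that motion in $C^2(B_{r_*-r_0})$. For small $\delta$, it is a diffeomorphism onto a set containing $B_{3r_0}(x)$. Define $\Phi$ as its inverse on that ball. Every atom in the ball is labelled by $y$, so part 1 follows.

**Part 2.** The map $(y')^{-1}\circ y$ sends $\Lambda\cap B_{6r_0}$ into $\Lambda\cap B_{r_*}$ and is within $2\delta$ of a rigid motion. There are only finitely many maps between these finite sets. For small $\delta$, it is therefore the restriction of a rigid motion $g$. This motion sends $0,a_1,a_2,a_3$ into $\Lambda$ and preserves volume, so $g\in G$. Equivariance gives $Iy=(Iy')\circ g$ on $B_{5r_0}$. Hence $\Phi'=g\circ\Phi$ on the common domain.

**Part 3.** The set of points at distance less than $r_0$ from an atom is open. If a point of $\Omega$ is at distance at most $r_0$ from an atom, that atom is regular. Its labelling supplies an atom within distance $r_0/2+\delta<r_0$ of the point. So the set is also relatively closed in $\Omega$. ∎
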